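\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfh}{\mathfrak{h}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\tg}{\widetilde{g}}
\newcommand{\og}{\overline{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}

\title{Stability and Uniqueness of Static Vacuum Spacetimes with $\Lambda<0$ in $3+1$ Dimensions}
\author{Claude}
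\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every three-dimensional asymptotically hyperbolic static triple with positive potential is strictly linearly stable. It therefore has the local positive mass property and is dynamically stable under the Ricci-harmonic flow. We then prove that such a triple is determined by its conformal infinity and its topology. Neither result restricts the curvature or the genus of the conformal infinity. The main tool is a sum-of-squares formula for the second variation in the conformal frame $V^2g$, which is always negatively curved.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,g)$ be a Riemannian $3$-manifold and $V$ a positive function. The Lorentzian metric $-V^2dt^2+g$ solves Einstein's vacuum equations with normalised negative cosmological constant exactly when
\begin{equation}\label{static}
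\nabla^2V=(\Ric_g+3g)V,\qquad \Delta V=3V,
\end{equation}
where $\Delta=\tr\nabla^2$. We then call $(M,g,V)$ a \textbf{static triple}. Equivalently, the \textbf{auxiliary metric} $\mfg=V^2d\tau^2+g$ on $\mathbb S^1\times M$ satisfies $\Ric_\mfg=-3\mfg$. With $\varphi=-\ln V$, static triples are self-similar solutions of List's Ricci-harmonic flow \cite{List} in the normalisation
\[
\partial_tg=-2(\Ric_g+3g-d\varphi\otimes d\varphi),\qquad \partial_t\varphi=\Delta\varphi+3.
\]

Jouttij\"arvi, Kr\"oncke and Yudowitz \cite{JKY} recently established a dichotomy for asymptotically hyperbolic static triples. Either the triple is dynamically stable and locally minimises the mass among metrics with $\scal\geq-6$, or an ancient flow emanates from it and nearby metrics have negative mass. They verified the first alternative near hyperbolic space. We show that in dimension three the second alternative never occurs, and we use this to settle the uniqueness problem for these spacetimes.

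\begin{definition}\label{def_filling}
A \textbf{static filling} of a closed Riemannian surface $(\Sigma,\gamma)$ is a static triple on the interior $M$ of a compact connected manifold $\overline M$ with boundary $\Sigma$, such that $\rho=1/V$ extends to a smooth boundary defining function and $\og=\rho^2g$ extends to a smooth metric inducing $\gamma$ on $\Sigma$. An \textbf{equivalence} of two fillings is an isometry that preserves $V$ and extends continuously to the identity of $\Sigma$.
\end{definition}

The spacetime then has no horizon, and its conformal infinity is $[-dt^2+\gamma]$. Every strictly static conformal infinity can be written in this form. A tensor on $\mathbb S^1\times M$ is called \textbf{static} if it is invariant under $O(2)$. The static symmetric $2$-tensors $\mfh=2\psi V^2d\tau^2+h$ are the variations of the pair $(g,V)$. Let $\Delta_E=\nabla^*\nabla-2\mathring R$ be the Einstein operator of $\mfg$.

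\begin{theorem}[Stability]\label{thm_stab}
For every static filling there is a constant $c>0$ such that
\[
(\Delta_E\mfh,\mfh)_{L^2}\geq c\,\|\mfh\|_{H^1}^2
\]
for all static symmetric $2$-tensors $\mfh\in H^2$.
\end{theorem}

\begin{corollary}\label{cor_stab}
Every static filling is a local maximiser of the expander entropy of \cite{JKY}. It has the local positive mass property and is dynamically stable under the Ricci-harmonic flow, in the sense of \cite[Theorems 1.8 and 1.9]{JKY}.
\end{corollary}

\begin{theorem}[Uniqueness]\label{thm_uniq}
Two static fillings of $(\Sigma,\gamma)$ are equivalent if and only if the same loops in $\Sigma$ are contractible in both. In particular, every metric on $S^2$ has at most one static filling, and every metric on $T^2$ has at most one for each choice of meridian.
\end{theorem}

Theorem \ref{thm_uniq} is a static counterpart of the fact that a convex cocompact hyperbolic $3$-manifold is determined by its topology and conformal boundary \cite{Marden}. The topological condition is needed, since a flat torus bounds one AdS soliton \cite{HM} for each meridian.

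Anderson, Chru\'sciel and Delay \cite{ACD} studied the existence of fillings when $\Sigma=S^2$ and $\gamma$ has non-negative curvature. In \cite{ACD2} they perturbed static fillings under the assumption that $\Delta_E$ has no kernel. The known criteria for this assumption require curvature conditions \cite{Koiso,Lee,ACD2}; see also \cite{FKS}. Global uniqueness was known for the round sphere \cite{BGH,CH,Qing,Wang} and, under various hypotheses, for flat tori \cite{GSW,ACD,BrH}. These proofs use the symmetry of the boundary or a positive mass theorem. The compactness theory of Chang and Ge \cite{CG} for Poincar\'e--Einstein $4$-manifolds assumes positive scalar curvature at infinity.

Our results appear to be special to dimension three. In $4+1$ dimensions, Copsey and Horowitz \cite{CoH} found numerically two static fillings of $S^1\times S^2$ with the same topology and boundary metric. We do not address the existence of static fillings, and our mass inequality is only local.

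The proofs have three ingredients. First, the \textbf{Einstein frame} metric $\tg=V^2g$ is negatively curved, and in this frame the second variation is a sum of squares in a suitable gauge. Second, this remains true when the potential energy of the scalar field $\ln V$ is replaced by a log-concave function. We use this freedom to modify the equations where $V$ is small, so that $V$ acquires an a priori lower bound while two given fillings remain solutions. Third, the geometry of the \textbf{optical metric} $\og$ gives a priori control near infinity. The number of fillings for the modified equations is then independent of $\gamma$, and we bound it by stretching handles.

Section \ref{sec_prelim} introduces the modified equations and studies $\tg$ and $\og$. Section \ref{sec_var} contains the second variation formula and the proof of Theorem \ref{thm_stab}. Sections \ref{sec_pert} and \ref{sec_apriori} give the perturbation theory and the a priori estimates, and Section \ref{sec_uniq} proves Theorem \ref{thm_uniq}. The appendix records an expansion of the total scalar curvature.

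\section{Preliminaries}\label{sec_prelim}

Throughout, $f=\ln V$. We identify static tensors with objects on $M$, and take $L^2$-norms using $\mfg$ and the measure $V\,dv_g$. We write $\beta_\mfg=-\dv+\frac12d\tr$ and $\delta^*_\mfg\omega=\frac12\mathscr L_{\omega^\sharp}\mfg$, so that $2\beta\delta^*=\nabla^*\nabla-\Ric$. Bounded geometry means a lower bound on the injectivity radius and bounds on all derivatives of the curvature.

\subsection{The Einstein Frame and Truncated Potentials}

For a positive function $\lambda=\lambda(f)$ put $a=-\lambda'/(2\lambda)$, and consider the system
\begin{equation}\label{EF}
\Ric_{\tg}=2\,df\otimes df-2\lambda\,\tg,\qquad \Delta_{\tg}f=a\lambda .
\end{equation}
It is the Euler--Lagrange system of
\[
\mathcal S=\int_M\big(-\scal_{\tg}+2|df|^2_{\tg}-2\lambda(f)\big)\,dv_{\tg}.
\]
By the conformal change formulas, \eqref{static} is the case $\lambda=3e^{-2f}$, $a=1$. The other case we allow is a \textbf{truncated potential}. Here $f_1<f_0$ are constants, $a$ is smooth and non-decreasing with $a(f_1)=0<a'(f_1)$, and $\lambda=3e^{-2f}$ on $[f_0,\infty)$. In both cases $a\le 1$, $a'\geq0$ and $\lambda V^2\leq3$.

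Replacing \eqref{static} by \eqref{EF} in Definition \ref{def_filling} defines a \textbf{$\lambda$-filling}. It solves \eqref{static} in the \textbf{vacuum region} $\{\rho<\rho_0\}$, where $\rho_0=e^{-f_0}$. For a static filling we put $\rho_0=\infty$.

In terms of $\mfg$, the system \eqref{EF} reads
\[
\cE(\mfg):=\Ric_\mfg+\lambda V^2\big(a\,V^2d\tau^2+(2-a)g\big)=0 .
\]
The $L^2$-gradient of $\mathcal S$ is $\cE-\frac12(\tr\cE)\mfg$. By diffeomorphism invariance, $\beta_\mfg\cE(\mfg)=0$ for every auxiliary metric. On a solution with $f$ bounded below we have $\Ric_\mfg\leq-cg<0$ on $TM$.

We set $y=\lambda-|df|^2_{\tg}$. By \eqref{EF}, the plane orthogonal to a $\tg$-unit vector $\nu$ has curvature
\begin{equation}\label{sec}
\tfrac12\scal_{\tg}-\Ric_{\tg}(\nu,\nu)=-y-2\,df(\nu)^2.
\end{equation}
The next lemma is a gradient estimate of a familiar type; compare \cite{Case,Chen}.

\begin{lemma}\label{lem_neg}
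On a $\lambda$-filling we have $a(f)\geq0$ and $y>0$. Hence $\tg$ is complete and negatively curved, and $|df|_g^2<3$. The curvature of $g$ and the form $df$ are bounded with all derivatives by constants depending only on $\lambda$.
\end{lemma}

\begin{proof}
At a minimum of $f$ we have $a\lambda=\Delta_{\tg}f\geq0$. Thus $a(f)\geq0$ everywhere, which means $f\geq f_1$ in the truncated case.

Put $\widehat g=\lambda\tg$, $A=-\frac12\ln\lambda$ and $\sigma=|df|^2_{\widehat g}=1-y/\lambda$. The operator $L=\lambda^{-1}\Delta_{\tg}=\Delta_{\widehat g}+\langle dA,d\,\cdot\rangle_{\widehat g}$ satisfies $Lf=a$, and \eqref{EF} becomes
\[
\Ric_{\widehat g}-\nabla_{\widehat g}^2A=(2-a^2)\,df\otimes df+(a^2+a'\sigma-2)\,\widehat g .
\]
Bochner's formula gives
\[
\tfrac12L\sigma=|\nabla^2_{\widehat g}f|^2+a'\sigma(1+\sigma)+(2-a^2)\sigma(\sigma-1)\geq(2-a^2)\sigma(\sigma-1).
\]
At infinity $|df|_g\to1$ by \eqref{opt} below, so $\sigma\to\frac13$. The strong maximum principle now gives $\sigma<1$.

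It follows that $V$ is $\sqrt3$-Lipschitz for $\tg$. For each $o\in M$, the metric $V(o)^{-2}\tg$ therefore has bounded curvature and bounded $|df|$ on the ball of radius $\frac14$ about $o$. Pull back by the exponential map and apply elliptic regularity to \eqref{EF} in harmonic coordinates. This gives the derivative bounds.
\end{proof}

\subsection{The Optical Metric}

In this subsection we use $\og$ unless stated otherwise. Let $z$ be the distance to $\Sigma$. Let $J$ be the area Jacobian of the normal exponential map of $\Sigma$, defined up to the cut time. In the vacuum region, \eqref{static} becomes
\begin{equation}\label{opt}
\Ric_{\og}=-2\rho^{-1}\nabla^2\rho,\qquad \rho\,\Delta\rho=3(|d\rho|^2-1).
\end{equation}
So $|d\rho|=1$ and $\nabla^2\rho=0$ on $\Sigma$. In particular $\Sigma$ is totally geodesic, $\rho=z+O(z^3)$ and $J=1+O(z^2)$. Also $|d\rho|=|df|_g<\sqrt3$ everywhere.

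The maximum principle in part (i) below appears in \cite{BGH,CS,HW}. Part (iii) is a static form of the Gao--Wald theorem \cite{GW}, proved by the method of Galloway's null splitting theorem \cite{Gal}.

\begin{lemma}\label{lem_opt}
There are $C,z_0>0$, depending only on $\rho_0$ and a lower bound for the Gauss curvature $K_\gamma$, such that every $\lambda$-filling has the following properties.
\begin{itemize}
\item[(i)] $|d\rho|^2\leq1+C\rho^2$ in the vacuum region.
\item[(ii)] $\rho\leq(1+Cz^2)z$ and $J\leq(1+Cz^2)(\rho/z)^2$ for $z\leq z_0$.
\item[(iii)] If $p,q\in\Sigma$ and $d_{\og}(p,q)<\rho_0$, then $d_{\og}(p,q)=d_\gamma(p,q)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $U=\rho^{-2}(1-|d\rho|^2)=V^2-|dV|_g^2$ satisfies
\[
\dv_g(V^{-1}dU)=-2V|\Ric_g+2g|_g^2\leq0 .
\]
On $\Sigma$, \eqref{opt} gives $\scal_{\og}=6U$ and $\Ric_{\og}(\partial_z,\partial_z)=2U$, so $U=K_\gamma$ by the Gauss equation. On $\{\rho=\rho_0\}$ we have $U\geq-2\rho_0^{-2}$. Apply the minimum principle.

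(ii) Let $r$ be a distance function that is smooth along a geodesic, and put $\theta=\frac12\Delta r-\rho'/\rho$. The Riccati equation and \eqref{opt} give
\begin{equation}\label{ray}
(\rho^2\theta)'\leq-\rho^2\theta^2 .
\end{equation}
For $r=z$, the function $w=\sqrt J/\rho$ has $w'/w=\theta$, so $\rho^2w'$ is non-increasing. It tends to $-1$ as $z\to0$. Integrating (i) gives the bound on $\rho$, and hence $w'\leq-z^{-2}+C$. Since $w-1/z\to0$ as $z\to 0$, we obtain $w\leq1/z+Cz$.

(iii) The double of $(\overline M,\og)$ is of class $C^2$. Hence a minimising path in $\overline M$ is a geodesic, and it either lies in $\Sigma$ or meets $\Sigma$ at most at its endpoints. Let $r_p,r_q$ be the distances from $p,q$, and let $Y\subset M$ be the closed set where $r_p+r_q=d_{\og}(p,q)$. If $Y$ is empty we are done.

Paths from $p$ to $q$ of length less than $\rho_0$ stay in the vacuum region. So if $o$ is near $Y$, a minimising geodesic $c$ from $p$ to $o$ stays there too. For the upper barrier $\eps+d(c(\eps),\cdot)$ of $r_p$ at $o$, \eqref{ray} gives $\rho^2\theta\leq(\int_\eps^{r_p}\rho^{-2})^{-1}$. This bound tends to $0$ with $\eps$, because $\rho(c(t))\leq\sqrt3\,t$. Thus
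\[
\Delta r_p-2\rho^{-1}\langle d\rho,dr_p\rangle\leq0
\]
near $Y$ in the barrier sense, and likewise for $r_q$. By Calabi's strong maximum principle $Y$ is open, so $Y=M$. By continuity, a third point of $\Sigma$ lies on a minimising path from $p$ to $q$. That path lies in $\Sigma$.
\end{proof}

The proof of (iii) also applies to the universal cover of a static filling, whose boundary is therefore connected. This is topological censorship \cite{GSWW}: $\Sigma$ is connected and $\pi_1(\Sigma)\to\pi_1(\overline M)$ is onto. By Lemma \ref{lem_neg}, $M$ is covered by $\R^3$ and hence irreducible. The loop theorem then shows that an orientable static filling is a handlebody. From now on $\Sigma$ is connected.

\section{The Second Variation}\label{sec_var}

In this section we prove Theorem \ref{thm_stab} and an estimate for the linearisation $\cE'$ of $\cE$.

We call a complete solution of \eqref{EF} \textbf{regular} if $g$ has bounded geometry, $df$ is bounded with all derivatives, $f$ is bounded below, $a(f)\geq0$, and $y\geq c\lambda$ for some $c>0$. Every $\lambda$-filling is regular. We work on a regular solution, and write $H^\infty$ for the static tensors whose derivatives of all orders lie in $L^2$.

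The coefficient of $s^2$ in $\mathcal S(\mfg+s\mfh)$ is
\begin{equation}\label{q}
q(\mfh)=\tfrac12\big(\cE'\mfh,\ \mfh-\tfrac12(\tr\mfh)\mfg\big)_{L^2}.
\end{equation}
Both $q$ and $\cE'$ are unchanged if we add $\mathscr L_X\mfg$ to $\mfh$, where $X\in H^\infty$ is a vector field on $M$.

\subsection{A Sum of Squares}

In this subsection, indices, pointwise norms and derivatives refer to $\tg$. The tensor $\mfh=2\psi V^2d\tau^2+h$ corresponds to the variation $(\widetilde h,\psi)$ of $(\tg,f)$, where $\widetilde h=V^2(h+2\psi g)$. Define a symmetric tensor $k$ by requiring that
\[
E_{ij}:=k_{ij}+\lambda^{-1}\psi_if_j+a\psi\,\tg_{ij}
\]
has symmetric part $\frac12\widetilde h$. We regard $E$ as a variation of an orthonormal coframe. The choice of its skew part is the key step. Put
\begin{gather*}
D_{lij}=\nabla_lE_{ij}-\nabla_iE_{lj},\qquad Z_i=D_{jij},\\
\vartheta=\tr k,\qquad \kappa=k(\nabla f,\cdot),\qquad \xi=(y/\lambda)\,d\psi .
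\end{gather*}

\begin{proposition}\label{prop_sos}
For $\mfh\in H^\infty$,
\begin{equation}\label{sos}
\begin{split}
q(\mfh)=\int_M\Big(&\tfrac12|D|^2+y|k|^2+\tfrac12|\xi|^2+\tfrac32|\xi-2\kappa|^2+2a'y\psi^2\\
&-|Z|^2+\vartheta\big(\langle df,2\xi-4\kappa\rangle-y\vartheta\big)\Big)\,dv_{\tg}.
\end{split}
\end{equation}
Moreover, with a prime denoting the linearisation in the direction $\mfh$,
\begin{equation}\label{constraint}
\mathcal C(\mfh):=\dv Z+2\lambda\vartheta=\tfrac12\big(\scal_{\tg}-2|df|^2+6\lambda\big)'.
\end{equation}
In particular $|\mathcal C(\mfh)|\leq C\lambda|\cE'\mfh|_\mfg$.
\end{proposition}

\begin{proof}
By density we may assume that $\mfh$ has compact support. As $(\tg,f)$ is a critical point, we may compute $q$ along the curve $(\tg(A_s\cdot,A_s\cdot),f+s\psi)$, where $A_s=\mathrm{Id}+sE$ and $Ee_i=E_{ij}e_j$. The skew part of $E$ is $\frac1{2\lambda}d\psi\wedge df$. This form is closed because $\lambda$ is a function of $f$. By Lemma \ref{lem_app}, the scalar curvature term of $\mathcal S$ contributes $\int(\frac12|D|^2-|Z|^2)$.

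For an endomorphism $B$ put $w_B=d\psi-df\circ B$ and $\sigma_2(B)=\frac12((\tr B)^2-\tr B^2)$. The coefficient of $s^2$ in $|d(f+s\psi)\circ A_s^{-1}|^2\det A_s$ is $T(E)$, where
\[
T(B)=|w_B|^2-2w_B(B\nabla f)+2(\tr B)\langle df,w_B\rangle+|df|^2\sigma_2(B).
\]
Write $E=B+a\psi\,\mathrm{Id}$, so that $B_{ij}=k_{ij}+\lambda^{-1}\psi_if_j$. Expanding gives
\[
T(E)=T(B)+2a\psi\langle df,d\psi\rangle .
\]
Since $\lambda''=(4a^2-2a')\lambda$, the coefficient of $s^2$ in $\lambda(f+s\psi)\det A_s$ is $\lambda(\sigma_2(B)-(a^2+a')\psi^2)$. Also
\[
\dv(2a\psi^2\nabla f)=4a\psi\langle df,d\psi\rangle+2a'|df|^2\psi^2+2a^2\lambda\psi^2 .
\]
Up to a divergence, the remaining terms of $\mathcal S$ therefore contribute
\begin{equation}\label{matter}
2|w_B|^2-4w_B(B\nabla f)+4(\tr B)\langle df,w_B\rangle-2y\sigma_2(B)+2a'y\psi^2 .
\end{equation}
With $t=\lambda^{-1}\langle df,d\psi\rangle$ we have $w_B=\xi-\kappa$, $B\nabla f=\kappa+t\,df$, $\tr B=\vartheta+t$, and
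\[
-2y\sigma_2(B)=y(|k|^2-\vartheta^2)+2\langle\kappa,\xi\rangle-2\vartheta\langle df,\xi\rangle .
\]
Thus \eqref{matter} equals
\[
2|\xi|^2-6\langle\xi,\kappa\rangle+6|\kappa|^2+y|k|^2+2a'y\psi^2+\vartheta\big(\langle df,2\xi-4\kappa\rangle-y\vartheta\big),
\]
which proves \eqref{sos}.

The skew part of $E$ does not contribute to $\dv Z$. Hence
\[
2\dv Z=\dv\dv\widetilde h-\Delta\tr\widetilde h=\scal'+\langle\Ric,\widetilde h\rangle .
\]
By \eqref{EF} and the definition of $k$,
\[
\langle\Ric,\widetilde h\rangle=2\widetilde h(df,df)-4\langle df,d\psi\rangle-12a\lambda\psi-4\lambda\vartheta=(-2|df|^2+6\lambda)'-4\lambda\vartheta .
\]
This proves \eqref{constraint}. Its right side is the linearised trace of the first equation in \eqref{EF}, which gives the last assertion.
\end{proof}

The second line of \eqref{sos} vanishes if $Z=0$ and $\mathcal C(\mfh)=0$. The condition $Z=0$ is related to Nester's gauge for orthonormal frames \cite{Nester}. It can always be achieved.

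\begin{lemma}\label{lem_proca}
For every $\mfh\in H^\infty$ there is a vector field $X\in H^\infty$ such that $\mfh+\mathscr L_X\mfg$ has $Z=0$.
\end{lemma}

\begin{proof}
Put $Y=\tg(X,\cdot)-\lambda^{-1}X(f)\,df$. Since $y\geq c\lambda$, the map $X\mapsto V^{-2}Y$ is an isomorphism on $H^\infty$. For the variation $\mathscr L_X\mfg$ we have $\psi=X(f)$ and $E_{ij}=\nabla_iX_j-\frac12(dY)_{ij}$. By \eqref{EF}, $\Ric(X)=-2\lambda Y$. Hence
\[
Z(\mathscr L_X\mfg)=\Ric(X)-\tfrac12d^*dY=-\tfrac12(d^*dY+4\lambda Y).
\]
We must solve $d^*dY+4\lambda Y=2Z(\mfh)$. Pair the left side with $V^{-2}Y$. Using $|df|^2\leq\lambda$, we get
\[
\int V^{-2}\big(|dY|^2-2\langle df\wedge Y,dY\rangle+4\lambda|Y|^2\big)dv_{\tg}\geq\int V^{-2}\big(\tfrac12|dY|^2+2\lambda|Y|^2\big)dv_{\tg}.
\]
The Lax--Milgram theorem gives a solution with $V^{-2}Y\in L^2$. Applying $d^*$ to the equation gives $2d^*(\lambda Y)=d^*Z(\mfh)$. Together, the two equations form an elliptic system for $V^{-2}Y$ whose coefficients are bounded with all derivatives with respect to $g$. So $V^{-2}Y\in H^\infty$.
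\end{proof}

\begin{proposition}\label{prop_est}
On a regular solution there are $c,C>0$ with the following properties.
\begin{itemize}
\item[(i)] If $\mfh\in H^\infty$ has $Z=0$, then $q(\mfh)\geq c\|\mfh\|_{L^2}^2-C\|\vartheta\|_{L^2}^2$.
\item[(ii)] Every $\mfh\in H^\infty$ satisfies $\|\mfh\|_{L^2}\leq C(\|\cE'\mfh\|_{L^2}+\|\beta\mfh\|_{L^2})$.
\end{itemize}
\end{proposition}

\begin{proof}
Recall that $dv_{\tg}=V^3dv_g$, and that $yV^2$ and $\lambda V^2$ lie between positive constants. By \eqref{sos}, $q(\mfh)+C\|\vartheta\|^2_{L^2}$ controls the squared $L^2$-norms of $V^{-2}k$, $d\psi$ and $\sqrt{a'}\,\psi$. From $\Delta f=a\lambda$ we get
\[
\int a\lambda\psi^2\,dv_{\tg}=-2\int\psi\langle df,d\psi\rangle\,dv_{\tg}.
\]
As $a+a'\geq c$ on the range of $f$, the norm of $\psi$ is controlled as well. This proves (i).

For (ii), let $\mfh_1=\mfh+\mathscr L_X\mfg$ be as in Lemma \ref{lem_proca}. By \eqref{constraint}, $\mfh_1$ has $|\vartheta|\leq C|\cE'\mfh|_\mfg$. So (i) and \eqref{q} give $\|\mfh_1\|_{L^2}\leq C\|\cE'\mfh\|_{L^2}$. Finally, $(\nabla^*\nabla-\Ric_\mfg)X=\beta\mfh_1-\beta\mfh$. Pairing with $X$ gives $\|X\|_{H^1}\leq C(\|\mfh_1\|_{L^2}+\|\beta\mfh\|_{L^2})$.
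\end{proof}

\subsection{Proofs of Theorem \ref{thm_stab} and Corollary \ref{cor_stab}}

\begin{proof}[Proof of Theorem \ref{thm_stab}]
Here $\lambda=3e^{-2f}$, and unmarked norms refer to $\mfg$. Since $\Delta_\mfg f=3$, integration by parts and Kato's inequality give
\[
\|\nabla\mfh\|_{L^2}^2\geq\int\big(\tfrac92-\tfrac94|df|^2\big)|\mfh|^2\,V dv_g .
\]
At infinity $|df|\to1$ and $2\mathring R\leq2+o(1)$. So the essential spectrum of $\Delta_E$ on static tensors lies in $[\frac14,\infty)$, and it suffices to exclude eigenvalues $\mu\leq0$.

Let $\mfh\in H^\infty$ be a static eigentensor with $\mu\leq0$. Its trace is annihilated by $\nabla^*\nabla+6-\mu$ and its divergence by $\nabla^*\nabla+3-\mu$, so both vanish. Hence $q(\mfh)=\frac14(\Delta_E\mfh,\mfh)_{L^2}\leq0$.

For a function $u$, the variation $2u\mfg$ has $\psi=u$ and $\widetilde h=4u\tg$. Therefore $\dv_{\tg}Z=-4\Delta_{\tg}u$ and $\vartheta=3u-\frac13\langle df,du\rangle$, so that
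\[
V^2\,\mathcal C(2u\mfg)=-4\Delta_\mfg u-2\langle df,du\rangle+18u .
\]
The $L^2$-product of the right side with $u$ is $4\|du\|^2_{L^2}+21\|u\|^2_{L^2}$. We can thus find $u\in H^\infty$ with $\mathcal C(\mfh+2u\mfg)=0$. By Lemma \ref{lem_proca} there is an $X$ such that
\[
\mfh_1=\mfh+2u\mfg+\mathscr L_X\mfg
\]
has $Z=0$. As $\mathcal C$ is gauge invariant, $\mfh_1$ also has $\vartheta=0$.

Transverse trace-free tensors are $q$-orthogonal to conformal variations, and the standard conformal second variation is $q(2u\mfg)=-6\|du\|^2_{L^2}-24\|u\|_{L^2}^2$. Proposition \ref{prop_est}(i) gives
\[
c\|\mfh_1\|_{L^2}^2\leq q(\mfh_1)=q(\mfh)+q(2u\mfg)\leq0 .
\]
So $\mfh=-2u\mfg-\mathscr L_X\mfg$. The two sides are $L^2$-orthogonal, and thus $\mfh=0$. We conclude that $\Delta_E\geq c>0$. As the curvature is bounded, the $H^1$-estimate follows.
\end{proof}

Of the asymptotics, this proof used only that $g$ has bounded geometry, its curvature tends to $-1$, $V\to\infty$ and $|df|_g\to1$.

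\begin{proof}[Proof of Corollary \ref{cor_stab}]
We use three facts from \cite[Sections 4.2, 5.2 and 6.1]{JKY}. Every pair near $\mfg$ can be moved by a diffeomorphism to $\mfg+\mfh$ with $\mfh$ small, static and divergence free. For such $\mfh$, the Hessian of the entropy at its critical point $\mfg$ is $-\frac1{12}(\Delta_E\mfh,\mfh)_{L^2}$. Near $\mfg$, the third derivative is bounded by $C\|\mfh\|_{C^{2,\alpha}}\|\mfh\|^2_{H^1}$. By Theorem \ref{thm_stab} and Taylor's formula, $\mfg$ is a local maximiser. Theorems 1.8 and 1.9 of \cite{JKY} state that local maximisers have the other two properties.
\end{proof}

\section{Perturbation Theory}\label{sec_pert}

From now on $\lambda$ is a fixed truncated potential, and a solution means a solution of \eqref{EF}. We need perturbation results that are uniform as the boundary develops long necks. The gauge and the barriers are adapted from \cite{GL,Biq}.

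\subsection{Tame Triples}

For a surface $(\Sigma,\gamma)$ put $\mfg_\gamma=r^{-2}(dr^2+d\tau^2+\gamma)$. We write $u=O(r^\delta)$ if $r^{-\delta}|\nabla^ju|$ is bounded for every $j$, with respect to $\mfg_\gamma$.

\begin{definition}
A complete connected triple $(M,g,V)$ is \textbf{tame} over a complete connected surface $(\Sigma,\gamma)$ if the following hold.
\begin{itemize}
\item[(T1)] $g$ and $\gamma$ have bounded geometry, $f$ is bounded below, and $df$ is bounded with all derivatives. Balls of radius $R\geq1$ in $\Sigma$ have area at most $CR$.
\item[(T2)] An open subset of $M$, the \textbf{collar}, is identified with $(0,2s_0)\times\Sigma$, and there $\mfg-\mfg_\gamma=O(r^{7/4})$.
\item[(T3)] The inclusion of $\Sigma\cong\{r=s_0\}$ into the \textbf{core} $M\setminus\{r<s_0\}$ is a quasi-isometry.
\end{itemize}
A family is \textbf{uniformly tame} if all the constants can be chosen uniformly.
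\end{definition}

A uniformly tame sequence with base points in $\Sigma_i$ has a subsequence converging to a tame triple in the pointed smooth sense, through diffeomorphisms that respect the collar charts. This follows from the Cheeger--Gromov theorem; condition (T3) ensures that the limit has only one collar.

Every tame solution is regular. Indeed, by passing to a pointed limit we may assume that $\inf f$ is attained, or that $\sup\sigma$ is attained if it exceeds $\frac12$. The proof of Lemma \ref{lem_neg} then applies. Equivalences of tame solutions are defined as in Definition \ref{def_filling}.

\begin{lemma}\label{lem_chart}
In the collar charts, an equivalence of tame solutions has the form $\exp Y$ with $Y=O(r^{7/4})$, where the constants depend only on the tameness constants. Between two tame solutions there is at most one equivalence.
\end{lemma}

\begin{proof}
An equivalence $F$ preserves $V$, so $r\circ F=r(1+O(r^{7/4}))$. Hence $F$ preserves $dr^2+\gamma$ up to a relative error $O(r^{7/4})$. Comparing Christoffel symbols gives $|\nabla dF|\leq Cr^{3/4}$ for this product metric. Thus $F$ is $C^1$ up to $\Sigma$, where $dF$ is an isometry fixing $T\Sigma$ and is therefore the identity. Integrating twice shows that $F$ moves points by at most $Cr^{11/4}$ in the product metric. The derivative bounds follow from the same comparison of Christoffel symbols.

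The self-equivalences thus form a group of isometries that are all arbitrarily $C^1$-close to the identity far out in the collar. Such a group is trivial.
\end{proof}

In particular, equivalences between two uniformly tame sequences subconverge to an equivalence between their limits.

\subsection{Gauge Fixing and Decay}

For a weight $w$ put $\|u\|_{C^{j,\alpha}_w}=\sup_ow(o)^{-1}\|u\|_{C^{j,\alpha}(B_1(o))}$. We write $C^{j,\alpha}_{5/3}$ when $w=V^{-5/3}$. Define
\[
\mathcal F(\mfa,\mfb)=\cE(\mfa)+\delta^*_\mfa\beta_\mfb\mfa .
\]
Then $\mathcal F(\mfb+u,\mfb)=\cE(\mfb)+P_\mfb u+Q(u)$, where $Q$ is at least quadratic and $P_\mfb$ equals $\frac12\nabla^*\nabla$ up to terms of order zero. In the vacuum region, $P_\mfb=\frac12\Delta_L+3$.

\begin{lemma}\label{lem_gauge}
Let $\mfg$ be a solution satisfying (T1), and let $t<\rho_0$ be such that $|df|_g^2\leq\frac95$ on $\{\rho\leq t\}$. Put $w=\min\{1,(\rho/t)^{5/3}\}$. If $\|\mfb-\mfg\|_{C^6_w}\leq\eps$ is small, there is a diffeomorphism $\Phi=\exp X$ of $M$ with $\beta_\mfb\Phi^*\mfg=0$ and
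\[
\|X\|_{C^{3,\alpha}_w}+\|\Phi^*\mfg-\mfb\|_{C^{2,\alpha}_w}\leq C\eps .
\]
The constants do not depend on $t$.
\end{lemma}

\begin{proof}
The linearisation in $X$ is $\nabla^*\nabla-\Ric_\mfg$, with $-\Ric_\mfg\geq c$ on $TM$. The weight $w$ is superharmonic for $\mfg$. By Kato's inequality, the maximum principle and Schauder estimates, this operator is an isomorphism $C_w^{3,\alpha}\to C_w^{1,\alpha}$ with uniformly bounded inverse. Apply the implicit function theorem.
\end{proof}

\begin{lemma}\label{lem_barrier}
Let $\mfb$ satisfy (T1) and be $\eps$-close to $\mfg_\gamma$ in $C^2$ on $\{r\leq s\}$, where $\eps$ and $s$ are small. Let $\delta\in\{\frac53,\frac74\}$, and let $w$ equal $(r/s)^\delta$ on $\{r\leq s\}$ and $1$ elsewhere. Every $u\in C^{2,\alpha}_{5/3}$ satisfies
\[
\|u\|_{C^{2,\alpha}_w}\leq C\Big(\|P_\mfb u\|_{C^{0,\alpha}_w}+\sup_{M\setminus\{r<s\}}|u|\Big),
\]
with $C$ independent of $s$. The same holds for $P_\mfb+t$ with $t\geq0$, and $C$ depending on $t$.
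\end{lemma}

\begin{proof}
On $\{r\leq s\}$ we have, up to small errors in the coefficients,
\[
-\Delta|u|-2|u|\leq2|P_\mfb u|,\qquad -\Delta r^\delta=\delta(3-\delta)r^\delta .
\]
For $\delta\in\{\frac32,\frac53,\frac74\}$ we have $\delta(3-\delta)\geq\frac{35}{16}>2$. Apply the Omori--Yau maximum principle to $|u|/(w+\eta r^{3/2})$, let $\eta\to0$, and use Schauder estimates.
\end{proof}

\begin{lemma}\label{lem_upgrade}
Let $\mfg$ be a solution satisfying (T1) and (T3) for a collar chart in which $\mfg-\mfg_\gamma=O(r^{5/3})$, with arbitrary constants. Suppose that $\mfg-\mfg_\gamma$ has $C^6$-norm at most $\eps$ on $\{r\leq3s\}$. If $\eps$ and $s$ are small in terms of the constants in (T1), then (T2) holds in a new chart, with constants depending only on $s$ and those in (T1). If $\Sigma$ is closed, then $\mfg$ is a $\lambda$-filling.
\end{lemma}

\begin{proof}
Let $G=d\tau^2+\gamma$, with Schouten tensor $\mathsf P$. Let $\mfb$ equal $r^{-2}(dr^2+G-r^2\mathsf P)$ on $\{r\leq s\}$ and $\mfg$ outside $\{r<2s\}$, with a cutoff in $r/s$ in between. By the Fefferman--Graham expansion, $\cE(\mfb)=O(r^3)$.

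If $t$ is small enough, depending on $\mfg$, then $\|\mfb-\mfg\|_{C^6_w}\leq C(\eps+s^2)$ for the weight of Lemma \ref{lem_gauge}. That lemma gives a tensor $u=\Phi^*\mfg-\mfb\in C^{2,\alpha}_{5/3}$ with $\|u\|_{C^{2,\alpha}}\leq C(\eps+s^2)$ and
\[
P_\mfb u=-\cE(\mfb)-Q(u).
\]
Apply Lemma \ref{lem_barrier} with $\delta=\frac53$ and absorb $Q(u)$. This bounds $u$ uniformly in $C^{2,\alpha}_{5/3}$. On $\{r\leq s/2\}$, elliptic regularity then gives $P_\mfb u=O(r^3)$ uniformly. The lemma with $\delta=\frac74$ yields (T2).

Now let $\Sigma$ be closed. We use two known results. By \cite[Propositions D and 6.5]{Lee}, if $u$ decays at a rate in $(0,3)$ and $(\Delta_L+6)u=O(r^\delta)$ with $\delta\in(0,3)$, then $u=O(r^\delta)$. Taking $\delta=\frac52$ shows that $\Phi^*\mfg$ is $C^2$ conformally compact. By \cite[Theorem A]{CDLS}, a $C^2$ conformally compact Einstein $4$-metric with smooth boundary metric $G$ has the form $r^{-2}(dr^2+G_r)$ near infinity, with $G_r$ smooth up to $r=0$ and $G_0=G$. This statement is local near the boundary; see also \cite{BH}. The normal form is determined by $G$, so it is $O(2)$-invariant. Hence $\mfg$ is a $\lambda$-filling.
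\end{proof}

\subsection{Local Existence and Uniqueness}

\begin{proposition}\label{prop_pert}
Let $\mfb_i$ be uniformly tame over $(\Sigma_i,\gamma_i)$, with $\sup|\cE(\mfb_i)|\to0$. The following hold for large $i$.
\begin{itemize}
\item[(i)] If the $\Sigma_i$ are closed, there are $\lambda$-fillings $\mfb_i+u_i$ of $(\Sigma_i,\gamma_i)$, uniformly tame in the same charts, with $\sup|u_i|\to0$.
\item[(ii)] Suppose that $\mfa_i$ and $\mfb_i$ are solutions, uniformly tame in the same charts, with $\sup|\mfa_i-\mfb_i|\to0$. Then they are equivalent, through diffeomorphisms tending to the identity.
\end{itemize}
\end{proposition}

\begin{proof}
We claim that
\begin{equation}\label{unif}
\|u\|_{C^{2,\alpha}_{5/3}}\leq C\|P_{\mfb_i}u\|_{C^{0,\alpha}_{5/3}}
\end{equation}
for all static $u\in C^{2,\alpha}_{5/3}$ and large $i$. Otherwise there are $u_i$ of norm one with $P_{\mfb_i}u_i\to0$. By Lemma \ref{lem_barrier}, $|u_i|\geq c$ at some point within bounded distance of the core. A pointed limit gives a tame solution $\mfg$ and a non-zero $u\in C^{2,\alpha}_{5/3}$ with
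\[
P_\mfg u=\cE'u+\delta^*\beta u=0 .
\]
Applying $\beta$ gives $(\nabla^*\nabla-\Ric)\beta u=0$. So $\beta u=0$ by the maximum principle, and then $\cE'u=0$.

By (T3) there are cutoff functions $\chi_R\to1$, supported over a ball of radius $CR$ in $\Sigma$, whose derivatives of positive order are $O(1/R)$. Since $\frac53>\frac32$ and $\Sigma$ has linear area growth, the squared $H^j$-norm of $u$ over this ball is $O(R)$ for every $j$. Proposition \ref{prop_est}(ii) gives $\|\chi_Ru\|^2_{L^2}\leq C/R$. Hence $u=0$, and this contradiction proves \eqref{unif}.

The tensors $\cE(\mfb_i)$ and $\mfa_i-\mfb_i$ are uniformly $O(r^{7/4})$. By interpolation they tend to zero in every $C^{j,\alpha}_{5/3}$.

(i) By Lemma \ref{lem_barrier}, $P_{\mfb_i}+t$ is semi-Fredholm for all $t\geq0$. It is invertible for large $t$ by the maximum principle. So $P_{\mfb_i}$ has index zero, and it is invertible by \eqref{unif}. The contraction principle gives $u_i\to0$ in $C^{2,\alpha}_{5/3}$ with $\mathcal F(\mfb_i+u_i,\mfb_i)=0$.

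Apply the Bianchi operator of $\mfb_i+u_i$ to this equation. It shows that $\beta_{\mfb_i}u_i$ is annihilated by $\nabla^*\nabla-\Ric$, so it vanishes. Thus $\cE(\mfb_i+u_i)=0$. Lemma \ref{lem_barrier} with $\delta=\frac74$ gives uniform tameness, and Lemma \ref{lem_upgrade} shows that these solutions are $\lambda$-fillings.

(ii) Lemma \ref{lem_gauge} gives $u_i=\Phi_i^*\mfa_i-\mfb_i\to0$ in $C^{2,\alpha}_{5/3}$ with $P_{\mfb_i}u_i=-Q(u_i)$. By \eqref{unif}, $u_i=0$ for large $i$.
\end{proof}

\section{A Priori Estimates}\label{sec_apriori}

We now show that $\lambda$-fillings are uniformly tame as soon as their boundaries are controlled.

\subsection{The Collar}

The following proof combines Lemma \ref{lem_opt} with a Besicovitch-type volume comparison, as used for filling volumes \cite{BI}, and with a logarithmic cutoff.

\begin{proposition}\label{prop_collar}
Consider closed surfaces of uniformly bounded geometry, and let $\eps>0$. There is an $s>0$ such that every $\lambda$-filling of one of them admits a diffeomorphism
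\[
(\rho,\Pi):\{\rho<s\}\to(0,s)\times\Sigma
\]
in which $\mfg-\mfg_\gamma$ has $C^6$-norm at most $\eps$. Near $\Sigma$, the map $\Pi$ is the nearest point projection $\pi$ of $\og$. In particular $\mfg-\mfg_\gamma=O(r^2)$, with constants depending on the filling.
\end{proposition}

\begin{proof}
Take a sequence of such fillings, points $q_i\in\Sigma_i$, and scales $s_i\to0$. Divide $\rho$ and all optical lengths by $s_i$; this does not change $g$. Let $x=(x_1,x_2)$ be normal coordinates on the ball of radius $s_i^{-1/2}$ about $q_i$ in the rescaled surface. By Lemma \ref{lem_opt}(iii), $x_1$ and $x_2$ are $(1+o(1))$-Lipschitz for $d_{\og}$. Extend them to functions $b_1,b_2$ on $\overline M$ with the same Lipschitz constant, and put $b=(b_1,b_2)$ and $B=(b,z)$.

\emph{Step 1: the volume defect tends to zero.} Parametrise points by the normal exponential map, with coordinates $(x,z)$. Put $j=|\mathrm{Jac}\,B|\,J$ before the cut time, and $j=0$ afterwards. Fix $T>0$ and let
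\[
e(x)=\int_0^T(1-j)_+\,dz .
\]
For $z\leq T$ before the cut time, Lemma \ref{lem_opt}(ii) and Hadamard's inequality give
\begin{equation}\label{defect}
j\leq(\rho/z)^2+o(1)\leq1+o(1),\qquad |\partial_zb|^2\leq4(1-j)_++o(1).
\end{equation}
Consequently $|b-x|^2\leq4Te(x)+o(1)$, and also $|b-x|\leq2T$.

Let $\eta\geq0$ be a compactly supported Lipschitz function on $\R^2$. The map $B$ is the identity on the boundary near $q_i$, and $|b-x|\leq 2T$. By degree theory it covers $\mathrm{supp}\,\eta\times[0,T]$. The area formula gives
\[
T\int\eta^2dx\leq\int\!\!\int_0^T\eta^2(b)\,j\,dz\,dx+o(1).
\]
Let $\Theta(x)$ be the supremum of $|d\eta|$ over the disc of radius $2T$ about $x$. Then
\[
\int\eta^2e\,dx\leq\int\!\!\int_0^T\big(\eta^2(b)-\eta^2(x)\big)j\,dz\,dx+o(1)\leq C_T\int\big(\eta\,\Theta\sqrt e+\Theta^2\big)dx+o(1).
\]
Hence $\int\eta^2e\leq C_T\int\Theta^2+o(1)$. With a logarithmic cutoff we can make $\int\Theta^2$ arbitrarily small while $\eta=1$ on a given disc. Therefore $e\to0$ in $L^1_{\mathrm{loc}}(\R^2)$ for every $T$.

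\emph{Step 2: non-collapsed limits are hyperbolic space.} Suppose that, before rescaling, points $o_i$ satisfy $\rho(o_i)=s_i\to0$ and
\begin{equation}\label{good}
z(o_i)\leq2\rho(o_i),\qquad \mathrm{vol}_g\,B_1(o_i)\geq\tfrac12\mathrm{vol}_{\mathbb H^3}B_1 .
\end{equation}
Take $q_i=\pi(o_i)$. By Lemma \ref{lem_neg}, a subsequence of $(M_i,g_i,\rho_i,o_i)$ converges smoothly to a complete static triple, and $B$ converges locally uniformly.

Since $J\leq1+o(1)$, Step 1 and \eqref{defect} show that $\rho-z\to0$ and $b-x\to0$ in measure on $g$-bounded sets. So in the limit $\rho=z$, and every compact set $K$ satisfies
\begin{equation}\label{vol}
\mathrm{vol}_{\og}(K)\leq|B(K)|.
\end{equation}
From $\rho=z$ we get $|d\rho|=1$. Then \eqref{opt} and Bochner's formula give $\nabla^2\rho=0$, so $\og$ is flat.

The three components of $B$ are $1$-Lipschitz. By \eqref{vol} and Hadamard's inequality, $dB$ is orthogonal almost everywhere, so $B$ is locally $1$-Lipschitz. Apply \eqref{vol} to the union of two disjoint small balls of equal radius. It shows that the Euclidean balls of that radius about the images of the centres do not overlap. Hence $B$ is injective and locally distance preserving. As $g$ is complete, $B$ is an isometry from $g$ onto the upper half-space model of $\mathbb H^3$, with last coordinate $\rho$.

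\emph{Step 3: the chart.} By Step 2, there is a uniform $s$ such that on $\{\rho<s\}$ the inequalities \eqref{good} imply their strict versions. The set where they hold is therefore open and closed in $\{\rho<s\}$, and it contains all points near $\Sigma$. Every component of $\{\rho<s\}$ reaches $\Sigma$, since $V$ has no local maximum in the vacuum region. So \eqref{good} holds on all of $\{\rho<s\}$.

Fix a smooth non-zero $\chi\geq0$ on $\R$, supported in $[-1,1]$ and positive near $0$. Let $\Pi(o)\in\Sigma$ be the centre of mass of the image under $\pi$ of the measure $\chi(d_g(o,\cdot)^2)\,dv_g$. In any limit as in Step 2, $\pi$ converges boundedly and in measure to the vertical projection of $\mathbb H^3$. By rotational symmetry, this averaging does not change the vertical projection. So the rescaled maps $(\Pi,\rho)$ converge smoothly to $B$.

After decreasing $s$ uniformly, $(\rho,\Pi)$ is thus a local diffeomorphism with the stated $C^6$-bound. For a fixed filling, $\Pi$ and $\pi$ become $C^7$-close at the scale of $g$ as $\rho\to0$, so we may interpolate to $\pi$ near $\Sigma$. The resulting map is a proper local diffeomorphism with one sheet near $\Sigma$, and hence a diffeomorphism.
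\end{proof}

\subsection{The Core}

Here we use the negative curvature of $\tg$ and the bound $f\geq f_1$ provided by the truncation.

\begin{proposition}\label{prop_tame}
Consider closed surfaces $(\Sigma,\gamma)$ of uniformly bounded geometry and uniformly linear area growth. Suppose that each bounds a handlebody $H$, which is cut into balls by finitely many disjoint discs. Suppose that each ball meets $\Sigma$ in a connected \textbf{piece} of uniformly bounded intrinsic diameter. Then the $\lambda$-fillings in which the boundaries of these discs are contractible are uniformly tame.
\end{proposition}

\begin{proof}
Fix a collar from Proposition \ref{prop_collar} with $\eps=\frac1{100}$, and let $\Omega$ be the corresponding core. We extend the identification $\Sigma\to\partial\Omega$ to a map $F:H\to M$, first over the discs and then over the balls. In each step we lift to the universal cover and cone off by $\tg$-geodesics, which is possible by Lemma \ref{lem_neg}.

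Metric balls in the universal cover are convex. So the image of each ball of $H$ lies within bounded $\tg$-distance of its piece. As $V\geq e^{f_1}$, the same is true for $g$. Composing with the retraction of the collar onto $\partial\Omega$, we may assume $F(H)\subset\Omega$. Then $F$ has degree one modulo $2$, so it is onto. Thus every point of $\Omega$ lies within bounded distance of the collar. With the curvature bounds of Lemma \ref{lem_neg}, this bounds the injectivity radius from below and proves (T1).

For (T3) it remains to bound $d_\gamma(p,q)$ when $p,q\in\partial\Omega$ are joined by a path of bounded length in $\Omega$. Put the path in general position. Its intersection numbers modulo $2$ with the images of the discs define a $1$-chain in the graph dual to the decomposition of $H$. The image of the boundary of each ball is null-homologous. So the boundary of this chain is the sum of the vertices corresponding to $p$ and $q$.

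Hence $p$ and $q$ are joined by a chain of adjacent pieces, all within bounded $g$-distance of the path. The part of the collar next to these pieces has volume at least $c\,d_\gamma(p,q)$, and it lies in a $g$-ball of bounded radius. Volume comparison bounds $d_\gamma(p,q)$.

Finally, apply Proposition \ref{prop_collar} with a smaller $\eps$. Lemma \ref{lem_upgrade} then gives (T2).
\end{proof}

\section{The Uniqueness Result}\label{sec_uniq}

Let $\Sigma$ be closed and orientable. Fix disjoint curves $\mu_1,\dots,\mu_p$ that cut it into a connected planar surface, where $p$ is the genus. Call a $\lambda$-filling \textbf{marked} if all the $\mu_j$ are contractible in it. Let $N(\gamma)$ be the number of equivalence classes of marked $\lambda$-fillings of $(\Sigma,\gamma)$. We show that $N\leq1$.

\subsection{Deforming the Boundary Metric}

\begin{lemma}\label{lem_count}
The number $\min\{N(\gamma),2\}$ does not depend on $\gamma$.
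\end{lemma}

\begin{proof}
The space of metrics is convex, so it suffices to show that $\{N\geq1\}$ and $\{N\geq2\}$ are open and closed. Let $\gamma_i\to\gamma$ smoothly.

Marked fillings of the $\gamma_i$ are uniformly tame by Proposition \ref{prop_tame}. By Lemma \ref{lem_upgrade}, they subconverge to a marked filling of $\gamma$. Suppose two such sequences have equivalent limits. We can transplant the equivalence to the sequences, and by Lemma \ref{lem_chart} they are then uniformly tame in the same charts. By Proposition \ref{prop_pert}(ii) they are eventually equivalent. So both sets are closed.

Conversely, let $\mfg$ be a marked filling of $\gamma$. Apply Proposition \ref{prop_pert}(i) to $\mfb_i=\mfg+\chi(r)r^{-2}(\gamma_i-\gamma)$, where $\chi$ is a cutoff equal to one near $r=0$. We obtain marked fillings of the $\gamma_i$ converging to $\mfg$. Since equivalences subconverge, inequivalent fillings remain inequivalent. So both sets are open.
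\end{proof}

\subsection{Spheres and Cylinders}

The AdS soliton \cite{HM} over the flat cylinder of circumference $\ell$ is
\begin{equation}\label{soliton}
g=dt^2+\cosh^{4/3}\!\big(\tfrac{3t}2\big)\Big(\tfrac49\tanh^2\!\big(\tfrac{3t}2\big)d\theta^2+dx^2\Big),\qquad V=\tfrac{4\pi}{3\ell}\cosh^{2/3}\!\big(\tfrac{3t}2\big).
\end{equation}
For small $\ell$ it has $f>f_0$, so it solves \eqref{EF}. The same holds for hyperbolic space with $V=\frac{2\pi}\ell\cosh t$, which fills the round sphere of circumference $\ell$.

\begin{lemma}\label{lem_sym}
If $\ell$ is small, these are the only tame solutions over the flat cylinder and the round sphere of circumference $\ell$, up to equivalence.
\end{lemma}

\begin{proof}
Let $G$ be $\R\times\mathbb S^1$ or $SO(3)$. Extend elements $\phi_i\to1$ of $G$ to diffeomorphisms of $M$ that tend to the identity and equal $\mathrm{id}\times\phi_i$ near $r=0$. By Proposition \ref{prop_pert}(ii), $\phi_i$ extends for large $i$ to an isometry preserving $V$, and these isometries tend to the identity. The extensions are unique by Lemma \ref{lem_chart}. So $G$ acts on the solution, with principal orbits diffeomorphic to $\Sigma$.

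By (T3), the orbit space is a half-line. If the orbit at its endpoint were a surface, it would be totally geodesic with non-negative curvature, contradicting \eqref{sec}. So it is a point, or a line fixed by $\mathbb S^1$.

Let $s$ be the $\tg$-distance from this orbit. Let $S$, $J$ and $K\geq0$ be the shape operator, area density and Gauss curvature of the orbits for $\tg$. Then \eqref{EF} gives
\[
(JS)'=J(K+2\lambda)\,\mathrm{Id},\qquad (Jf')'=Ja\lambda .
\]
At $s=0$ we have $Jf'=0$, and $JS$ is a non-negative multiple of the projection to the direction of the rotations. Let $L(s)$ be the circumference of the orbits. As $0\leq a\leq1$, we obtain $L'/L\geq2f'\geq0$. Hence $V$ is non-decreasing, and $L/V^2$ is non-decreasing with limit $\ell$.

Negative curvature gives $L\geq2\pi s$, while $V\leq V(0)+\sqrt3\,s$. Taking $s=V(0)/\sqrt3$ yields
\[
V(0)\geq\frac{\pi}{2\sqrt3\,\ell}.
\]
For small $\ell$ the solution therefore solves \eqref{static} everywhere.

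In the spherical case it is hyperbolic space, by Birkhoff's theorem. In the cylindrical case let $t$ be the $g$-distance from the axis. Let $W$ and $I$ be the shape operator and volume density of its level sets in $\mfg$. Then $(IW)'=3I\,\mathrm{Id}$ and $I'=\tr(IW)$. Up to a constant factor $I=\sinh3t$, and $IW(0)$ is three times the projection to the $\theta$-direction. Integrating gives \eqref{soliton}.
\end{proof}

Together with Lemma \ref{lem_count}, this gives
\begin{equation}\label{sphere}
N(\gamma)=1\quad\text{for every metric $\gamma$ on $S^2$.}
\end{equation}

\subsection{Proof of Theorem \ref{thm_uniq}}

\begin{proposition}\label{prop_N}
In every genus, $N(\gamma)\leq1$ for all $\gamma$.
\end{proposition}

\begin{proof}
Fix $\ell$ as in Lemma \ref{lem_sym}. Let $\gamma_L$ be a metric for which each $\mu_j$ is the middle circle of a flat neck of circumference $\ell$ and length $2L$. On the rest of $\Sigma$, which we call the body, let $\gamma_L$ be independent of $L$. Cutting the necks into pieces of length about one, we see that Proposition \ref{prop_tame} applies uniformly in $L$.

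Suppose the assertion fails. By Lemma \ref{lem_count}, each $\gamma_L$ has inequivalent marked fillings $A_L$ and $B_L$. Along a sequence $L\to\infty$, with base point in the body, they converge to tame solutions $A_\infty$ and $B_\infty$ over a planar surface with $2p$ cylindrical ends.

We will use the following consequence of Lemma \ref{lem_sym}. Let a uniformly tame sequence of solutions be based at points lying deeper and deeper in such necks or ends. Then every limit is tame over the cylinder, so the sequence converges to the soliton \eqref{soliton}.

\emph{Step 1: $A_\infty$ and $B_\infty$ are equivalent.} Consider spheres made of two fixed caps joined by an increasingly long flat cylinder of circumference $\ell$. They have $\lambda$-fillings by \eqref{sphere}, and these are uniformly tame. A limit based in one cap is a tame solution $\mathcal K$ over a plane with one cylindrical end.

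Along each of their ends, $A_\infty$ and $\mathcal K$ converge to the soliton. Truncate each end of $A_\infty$ at length $i$, and attach a copy of $\mathcal K$ truncated at length $i$. On the overlaps, identify both with a part of the soliton and interpolate between the two metrics. By Lemma \ref{lem_chart}, the collar charts can be interpolated as well.

We obtain uniformly tame metrics $\mfb_i$ over spheres $(S^2,\gamma_i')$, with $\sup|\cE(\mfb_i)|\to0$. Proposition \ref{prop_pert}(i) perturbs them to $\lambda$-fillings $A_i'$, which converge to $A_\infty$ when based in the body. In the same way, $B_\infty$ gives $\lambda$-fillings $B_i'$ of the same metrics $\gamma_i'$. By \eqref{sphere}, $A_i'$ and $B_i'$ are equivalent. These equivalences subconverge to an equivalence $A_\infty\to B_\infty$.

\emph{Step 2: $A_L$ and $B_L$ are equivalent for large $L$.} By Step 1, there are $R_L\to\infty$ and almost isometric identifications of $A_L$ with $B_L$ over the $2R_L$-neighbourhood of the body, with errors tending to zero. Around each point of a neck at distance at least $R_L$ from the body, both fillings are close to the soliton over a long interval. This gives further local identifications, with errors tending to zero uniformly.

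On an overlap, two of these identifications differ by maps that subconverge to a self-equivalence of the soliton. By Lemma \ref{lem_chart} this is the identity. We may therefore interpolate to obtain a single map $F_L:A_L\to B_L$. It is a proper local diffeomorphism with one sheet over the collar, so it is a diffeomorphism. In the collar charts it has the form $\exp Y$, with $Y=O(r^{7/4})$ uniformly.

Thus $F_L^*B_L$ and $A_L$ are uniformly tame in the same charts, and their difference tends to zero uniformly. By Proposition \ref{prop_pert}(ii) they are equivalent for large $L$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_uniq}]
Equivalent fillings clearly have the same contractible loops. Conversely, take two static fillings with the same contractible loops. Choose a truncated potential with $f_0$ below the minimum of $f$ on both. Then both are $\lambda$-fillings.

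If $\Sigma$ is orientable, both fillings are handlebodies by Section \ref{sec_prelim}. Let $\mu_1,\dots,\mu_p$ be a complete system of meridians for the first. These curves are contractible in the second as well. So both fillings are marked, and Proposition \ref{prop_N} shows that they are equivalent.

If $\Sigma$ is not orientable, apply this to the orientation double covers. The resulting equivalence is unique by Lemma \ref{lem_chart}. It therefore commutes with the deck transformations and descends.
\end{proof}

\appendix
\section{Appendix}

The following is a special case of the teleparallel form of the Einstein--Hilbert action.

\begin{lemma}\label{lem_app}
Let $(M,g)$ be a Riemannian $3$-manifold, and let $E$ be a compactly supported endomorphism field whose skew part is a closed $2$-form. Put $A_s=\mathrm{Id}+sE$, $g_s=g(A_s\cdot,A_s\cdot)$, $D_{lij}=\nabla_lE_{ij}-\nabla_iE_{lj}$ and $Z_i=D_{jij}$. Then the coefficient of $s^2$ in $-\int\scal_{g_s}dv_{g_s}$ is $\int(\frac12|D|^2-|Z|^2)\,dv_g$.
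\end{lemma}

\begin{proof}
The connection $A_s^{-1}\circ\nabla\circ A_s$ preserves $g_s$. Write the Levi-Civita connection of $g_s$ as this connection plus a tensor $K$, with $K_{lij}$ skew in $i,j$. Absence of torsion gives
\[
sD_{lij}+K_{lij}-K_{ilj}=O(s^2).
\]
The cyclic sum of $D$ vanishes, because the skew part of $E$ is closed. Hence $K_{lij}=sD_{ijl}+O(s^2)$, and also $D_{mjl}D_{jlm}=-\frac12|D|^2$.

Let $R_s$ be the scalar curvature of $A_s^{-1}\circ\nabla\circ A_s$ with respect to $g_s$. Up to a divergence,
\[
R_s-\scal_{g_s}=\sum_{l,m}\langle[K_l,K_m]e_m,e_l\rangle=-K_{mmj}K_{llj}-K_{lmj}K_{mjl}=s^2\big(\tfrac12|D|^2-|Z|^2\big)+O(s^3).
\]
Finally, $R_s\,dv_{g_s}$ is the contraction of the curvature of $\nabla$ with $(\Lambda^2A_s^{-1})\det A_s$. In dimension three this is linear in $A_s$, so it has no term of order $s^2$.
\end{proof}

\end{document}
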